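\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{cite}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Chat}{\widehat{\mathbb C}}
\newcommand{\Hm}{\mathcal H}
\newcommand{\Ca}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\osc}{\operatorname{osc}}
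\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\dd}{\,d}
\newcommand{\dbar}{\overline\partial}
\newcommand{\ol}{\overline}

\title{\bfseries Rigidity of Smith's slope, continuous analytic capacity,\\ and the Cauchy capacity problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Analytic capacity was recently shown to be strongly subadditive. We first determine, for arbitrary sets, when equality holds in the subadditivity inequality and in the bound for Smith's slope. Apart from trivial cases, this happens only on a straight line. Secondly, we prove that the continuous analytic capacity of a Borel set is the least analytic capacity that remains after a set of $\sigma$-finite length is deleted. Hence continuous analytic capacity is also strongly subadditive. We then prove that analytic capacity equals Cauchy capacity for every compact plane set. Finally, we disprove a monotonicity conjecture of Younsi and Ransford which would have strengthened subadditivity.
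\end{abstract}

\medskip
\noindent\textbf{Keywords.} Analytic capacity, continuous analytic capacity, Cauchy capacity, subadditivity, generalized analytic functions, Menger curvature.

\medskip
\noindent\textbf{2020 Mathematics Subject Classification.}
Primary 30C85, 30E20. Secondary 30E10, 30G20, 28A12.

\section{Introduction}\label{sec1}

\subsection{From the slope bound to the cases of equality}
Let $E\subset\C$ be compact, and let $\Omega_E$ be the unbounded component of $\Chat\setminus E$. The analytic capacity of $E$, due to Ahlfors \cite{A1947}, is
\[
 \gamma(E)=\sup\{|f'(\infty)|: f\in H^\infty(\Omega_E),\ \|f\|_\infty\le1,\ f(\infty)=0\},
\]
where $f'(\infty)$ is the coefficient of $1/z$ at infinity. For a Borel set, $\gamma$ denotes the supremum over its compact subsets.

Tolsa \cite{T2003} proved that $\gamma$ is semiadditive, as Vitushkin \cite{V1967} had asked. Smith \cite[Section~19]{ST1974} asked for the exact inequality
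\begin{equation}\tag{SA}\label{SA}
 \gamma(X\cup Y)\le\gamma(X)+\gamma(Y).
\end{equation}
He also asked for its infinitesimal form $a_E(z)\le1$. Here
\[
 a_E(z)=\lim_{s\downarrow0}\frac{\gamma(E\cup\ol D(z,s))-\gamma(E)}{s},\qquad z\in\Omega_E\setminus\{\infty\},
\]
is the \emph{slope}, whose existence he proved in \cite{S1974}. Zhong \cite{Z2026} established the slope bound and deduced \eqref{SA} when one set is a continuum or lies on a line. Sarkar \cite{Sar2026} then proved the strong subadditivity inequality
\begin{equation}\tag{SSA}\label{SSA}
 \gamma(X\cup Y)+\gamma(X\cap Y)\le\gamma(X)+\gamma(Y)
\end{equation}
for all compact sets, using theta functions on the doubles of circle domains. He concluded that $\gamma$ is a Choquet capacity.

Both proofs reach general sets by approximation, which does not preserve strict inequalities. Zhong \cite[Corollary~3.3]{Z2026} described the case $a_E(z)=1$ when $\Omega_E$ is finitely connected. Our first result removes this restriction and also settles equality in \eqref{SA}.

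\begin{maintheorem}\label{thmA}
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item Let $E$ be compact and let $z\in\Omega_E$ be finite. Then $a_E(z)=1$ if and only if $\gamma(E\setminus\ell)=0$ for some line $\ell$ through $z$.
\item Let $X,Y$ be Borel sets of positive and finite analytic capacity. Equality holds in \eqref{SA} if and only if $\gamma(X\cap Y)=0$ and $\gamma((X\cup Y)\setminus\ell)=0$ for some line $\ell$.
\end{enumerate}
\end{maintheorem}

In the proof we replace a set by a weight $m\ge0$, and the Garabedian boundary condition by the equation $\dbar F=m\ol F$. This first gives a short proof of Sarkar's theorem, which we include so that our results do not depend on \cite{Sar2026}. It then gives an expansion for three small sets of arbitrary shape, whose leading term is the squared Menger curvature of their positions (Proposition~\ref{prop:three}). The expansion extends a formula of Mel'nikov \cite{Me1995} for disks. It is a third-order counterpart of \cite[Proposition~6.2]{Z2026}. We do not classify equality in \eqref{SSA} when $X\cap Y$ has positive capacity.

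\subsection{From analytic capacity to the continuous and Cauchy capacities}
The \emph{continuous analytic capacity} $\alpha(E)$ is defined like $\gamma(E)$, with test functions that are continuous on $\Chat$ and holomorphic off $E$. It is extended to Borel sets in the same way. Together with $\gamma$, it governs uniform rational approximation \cite{V1967}. Tolsa \cite{T2004} proved that $\alpha$ is countably semiadditive. The exact inequality does not follow from \eqref{SA} by outer approximation, because $\alpha$ is not continuous from above. We obtain it from an identity between the two capacities. Here \emph{length} means the Hausdorff measure $\Hm^1$.

\begin{maintheorem}\label{thmB}
For every Borel set $X\subset\C$,
\begin{equation}\label{eq:ess}
 \alpha(X)=\min\{\gamma(X\setminus S): S\text{ is a Borel set of $\sigma$-finite length}\}.
\end{equation}
Consequently
\[
 \alpha(X\cup Y)+\alpha(X\cap Y)\le\alpha(X)+\alpha(Y)
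\]
for all Borel sets $X,Y$. On Borel sets, $\alpha$ is continuous along increasing sequences and countably subadditive. If $\alpha(X)$ and $\alpha(Y)$ are positive and finite, then $\alpha(X\cup Y)<\alpha(X)+\alpha(Y)$.
\end{maintheorem}

The \emph{Cauchy capacity} $\gamma_c(E)$ is the supremum of $|\mu(E)|$ over complex measures $\mu$ on $E$ whose Cauchy transform $\Ca\mu(z)=\int(z-w)^{-1}\dd\mu(w)$ has modulus at most one off $E$. Clearly $\gamma_c\le\gamma$, and $\gamma\le C\gamma_c$ by \cite{T2003}. The following problem is discussed in \cite{Y2018,YS2018}.

\begin{question}\label{que1}
Is $\gamma_c(E)=\gamma(E)$ for every compact set $E$?
\end{question}

Havinson \cite{H1961} proved the equality for sets of finite Painlev\'e length, and Younsi \cite{Y2018} found further sufficient conditions. Zhong \cite[Theorem~C]{Z2026} proved it for sets of $\sigma$-finite length whose rectifiable part has finite length. We show that no hypothesis is needed.

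\begin{maintheorem}\label{thmC}
For every compact $K\subset\C$ one has $\gamma_c(K)=\gamma(K)$. More precisely, for each $\varepsilon>0$ there is a complex measure $\mu$ on $K$ with $\|\Ca\mu\|_{L^\infty(\C)}\le1$ and $|\mu(K)|>\gamma(K)-\varepsilon$.
\end{maintheorem}

One cannot in general take $\varepsilon=0$, since the Ahlfors function need not be a Cauchy transform \cite{Y2018}.

The proofs of Theorems~\ref{thmB} and~\ref{thmC} use three classical ideas. A Cantor scheme, in the style of Dellacherie's theory of thin sets \cite{De1972}, selects the set $S$. Outside $S$, Tolsa's theorems and Vitushkin's scheme give bounded approximation by continuous Cauchy transforms, with an uncontrolled constant; compare \cite{GG1969}. Davie's device of taking powers \cite{Da1972} then reduces the constant to one. For Theorem~\ref{thmC}, continuity of $\gamma$ from below allows us to separate $S$ from the rest of $K$.

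Section~\ref{sec2} states the results that we quote. Section~\ref{sec3} introduces weights and proves \eqref{SSA}. Theorems~\ref{thmA}, \ref{thmB} and~\ref{thmC} are proved in Sections~\ref{sec4}, \ref{sec5} and~\ref{sec6}. Section~\ref{sec7} disproves the conjecture of Younsi and Ransford \cite[Conjecture~8.1]{YR2013} on disks of a common radius.

\section{Capacity, curvature, and localization}\label{sec2}

\subsection{Definitions and conventions}
Disks $D$ are open unless barred, and $tD$ is the concentric disk with $t$ times the radius. Test functions for $\gamma(E)$ are extended by zero off $\Omega_E$. They are then elements of $L^\infty(\C)$, holomorphic off $E$.

We write $dA$ for area measure divided by $\pi$, and $\Ca\phi$ for $\Ca(\phi\dd A)$, so that $\dbar\Ca\phi=\phi$. Suppose that $W$ is continuous on $\C\setminus\{z\}$ and holomorphic at infinity, that $\dbar W$ is an integrable function off $z$, and that $(\zeta-z)W(\zeta)\to b$ as $\zeta\to z$. Green's formula then gives
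\begin{equation}\label{eq:green}
 W'(\infty)=b+\int\dbar W\dd A .
\end{equation}

The following facts are classical \cite{Ga1972,T2014}. Both $\gamma$ and $\alpha$ of a disk equal its radius. The capacity $\gamma$ is continuous along decreasing sequences of compact sets, and $\gamma\le\Hm^1$. On subsets of a line, $\gamma=\Hm^1/4$ (Pommerenke \cite{P1960}). A bounded function that is holomorphic off a compact set $R$ of finite length and vanishes at infinity is the Cauchy transform of a measure on $R$.

\subsection{Tolsa's theorems}
Let $c(x,y,z)$ be the reciprocal of the radius of the circle through three points, with $c=0$ for collinear points. For a finite positive measure $\mu$ put
\[
 \Theta_\mu(x)=\limsup_{r\downarrow0}\frac{\mu(D(x,r))}r,\qquad
 U_\mu(x)=\sup_{r>0}\frac{\mu(D(x,r))}r+\Bigl(\iint c(x,y,z)^2\dd\mu(y)\dd\mu(z)\Bigr)^{1/2}.
\]
The sets $\{\Theta_\mu>1/n\}$ have finite length. If $\Theta_\mu\equiv0$, then $\mu$ vanishes on sets of $\sigma$-finite length. For both facts see \cite[Theorem~6.9]{Ma1995}.

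\begin{theorem}[Tolsa \cite{T2003,T2004}]\label{thm:tolsa}
For compact $K$, with absolute constants of comparability and suprema over positive measures supported on $K$,
\begin{align}
 \gamma(K)&\approx\sup\{\mu(K):U_\mu\le1\},\label{eq:T1}\\
 \alpha(K)&\approx\sup\{\mu(K):U_\mu\le1,\ \Theta_\mu\equiv0\},\label{eq:T2}\\
 \alpha(K)&\approx\sup\{\mu(K):\Ca\mu\text{ is continuous and }|\Ca\mu|\le1\}.\label{eq:T3}
\end{align}
\end{theorem}

In \eqref{eq:T3}, continuity means agreement almost everywhere with a continuous function. The conditions in \eqref{eq:T1} and \eqref{eq:T2} are preserved when $\mu$ is restricted to a compact subset.

\subsection{Vitushkin's operator}
For $f\in L^\infty(\C)$ and $\varphi\in C_c^\infty(\C)$, let
\[
 T_\varphi f=\varphi f-\Ca(f\dbar\varphi),\qquad
 \langle\dbar f,\varphi\rangle=(T_\varphi f)'(\infty)=-\int f\,\dbar\varphi\dd A .
\]
Then $\dbar T_\varphi f=\varphi\dbar f$, and $T_\varphi f$ is continuous if $f$ is. Suppose that $\varphi$ is supported in a disk $D$ of radius $r$ and that $f$ is holomorphic off a compact set $P$. Then \cite[Chapter~VIII]{G1969}
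\begin{equation}\label{eq:loc}
 \|T_\varphi f\|_\infty\le Cr\|\nabla\varphi\|_\infty\osc_Df,\qquad
 |\langle\dbar f,\varphi\rangle|\le\|T_\varphi f\|_\infty\,\kappa(P\cap D).
\end{equation}
Here $\osc$ is the essential oscillation and $\kappa=\gamma$. If $f$ is continuous, one may take $\kappa=\alpha$.

\section{Weights and strong subadditivity}\label{sec3}

\subsection{The weighted extremal problem}
Let $m$ be a bounded Borel function with compact support, for the moment complex valued. Consider the equation
\begin{equation}\label{eq:vekua}
 \dbar F=m\ol F .
\end{equation}
Its continuous solutions lie in $W^{1,p}_{\rm loc}$ for all finite $p$, so the product and chain rules apply.

We use the similarity principle of Bers and Vekua \cite{Ve1962}. Let $F$ be a continuous solution on $\C\setminus\{z\}$, and put $s=\Ca(m\ol F/F)$, with the quotient read as zero where $F=0$. Then $s\in C(\Chat)$, $s(\infty)=0$, and $\dbar(e^{-s}F)=0$. Thus
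\begin{equation}\label{eq:sim}
 F=e^sH,\qquad H\text{ holomorphic on }\C\setminus\{z\}.
\end{equation}

The real-linear operator $F\mapsto\Ca(m\ol F)$ is compact on $C(\Chat)$. A fixed point vanishes at infinity, so it is zero by \eqref{eq:sim} and Liouville's theorem. By the Fredholm alternative, for each $\eta\in\C$ there is a unique $F_\eta\in C(\Chat)$ with $F_\eta=\eta+\Ca(m\ol{F_\eta})$. Since $F_\eta$ is real-linear in $\eta$, we can write $F_\eta=\eta q+\ol\eta h$, where
\begin{equation}\label{eq:pair}
 \dbar q=m\ol h,\qquad \dbar h=m\ol q,\qquad q(\infty)=1,\qquad h(\infty)=0 .
\end{equation}
By \eqref{eq:sim}, $F_\eta=\eta e^s$ has no zeros when $\eta\ne0$. Hence $|q|\ne|h|$ everywhere, and so $|h|<|q|$.

For supports in a fixed disk, the operator has norm $O(\|m\|_{L^3})$. Therefore $q,h\in C(\Chat)$ depend smoothly on $m$ in the $L^3$ norm. The system \eqref{eq:pair} is familiar from inverse scattering; see for instance \cite{BU1997}.

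We call $m$ a \emph{weight} if $m\ge0$, and we then define
\[
 \Gamma(m)=h'(\infty),\qquad a_m=|q|^2-|h|^2>0 .
\]

\begin{lemma}\label{lem:ext}
Let $m$ be a weight.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item One has $\Gamma(m)=\int m(|q|^2+|h|^2)\dd A$ and $q'(\infty)=0$.
\item If $g\in C(\Chat)$, $g(\infty)=0$, $|g|\le1$ and $|\dbar g|\le m(1-|g|^2)$, then $|g'(\infty)|\le\Gamma(m)$.
\item One has $\Gamma(m)\le\gamma(\supp m)$. For a bounded open set $U$, $\Gamma(t\one_U)\to\gamma(U)$ as $t\to\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Apply \eqref{eq:green} to $qh$, using $\dbar(qh)=m(|q|^2+|h|^2)$. Next, $\dbar(F_\eta^2)=2m|F_\eta|^2$ is real. Hence $(F_\eta^2)'(\infty)=2\eta^2q'(\infty)+2|\eta|^2\Gamma(m)$ is real for every $\eta$, which forces $q'(\infty)=0$.

(b) Apply \eqref{eq:green} to $q^2g$. Since $2|qg||h|\le|qg|^2+|h|^2$,
\[
 |g'(\infty)|\le\int m\bigl(|q|^2(1-|g|^2)+2|q||h||g|\bigr)\dd A\le\int m(|q|^2+|h|^2)\dd A .
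\]

(c) The function $h/q$ is a test function for $\supp m$, with derivative $\Gamma(m)$ at infinity. This proves the first assertion. Exhausting $U$ by compact sets and using continuity in $L^3$, we get $\Gamma(t\one_U)\le\gamma(U)$.

Conversely, take a test function $f$ for a compact subset of $U$. Convolve it with a radial mollifier of small support, and multiply by $1-\varepsilon$. The result $g$ equals $(1-\varepsilon)f$ near infinity, and $\dbar g$ is bounded and supported in $U$. So (b) applies with $m=t\one_U$ for all large $t$, and $\Gamma(t\one_U)\ge(1-\varepsilon)|f'(\infty)|$.
\end{proof}

\subsection{The second variation}

\begin{proposition}\label{prop:var}
Let $m,k$ be weights. For $t\ge0$ and $z\in\C$,
\[
 \frac{d}{dt}\Gamma(m+tk)=\int k\,a_{m+tk}\dd A,\qquad \frac{d}{dt}a_{m+tk}(z)\le0 .
\]
\end{proposition}
\begin{proof}
It suffices to treat $t=0$. We denote $t$-derivatives by dots and write $a=a_m$.

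Call $(u,v)$ a \emph{pair} if $\dbar u=m\ol v$ and $\dbar v=m\ol u$. Then $(\lambda u+\tau v,\ol\lambda v+\ol\tau u)$ is also a pair for all $\lambda,\tau\in\C$. Let $(u,v)$ be a pair, and suppose that $\dbar x=m\ol y+\phi_1$ and $\dbar y=m\ol x+\phi_2$. Since $m$ is real,
\begin{equation}\label{eq:bil}
 \Re\dbar(uy-vx)=\Re(u\phi_2-v\phi_1).
\end{equation}
This applies to $(x,y)=(\dot q,\dot h)$, with $\phi_1=k\ol h$ and $\phi_2=k\ol q$. Both $\dot q$ and $\dot h$ vanish at infinity. Taking $(u,v)=(q,h)$ and using \eqref{eq:green}, we obtain $\dot\Gamma=\int ka\dd A$.

Now fix $z$. Let $q_z,h_z$ solve \eqref{eq:pair} for the complex coefficient $m(\zeta)(\zeta-z)/(\ol\zeta-\ol z)$, and put
\[
 u(\zeta)=\frac{h_z(\zeta)}{\zeta-z},\qquad v(\zeta)=\frac{q_z(\zeta)}{\zeta-z}.
\]
This is a pair for $m$ on $\C\setminus\{z\}$. It satisfies $|u|<|v|$, $u'(\infty)=0$ and $v'(\infty)=1$.

We first find the residues $u_0=h_z(z)$ and $v_0=q_z(z)$. Apply \eqref{eq:bil} and \eqref{eq:green} with $(x,y)=(\lambda q+\tau h,\ol\lambda h+\ol\tau q)$. With $q,h$ evaluated at $z$, this gives
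\[
 -\Re\lambda=\Re\bigl[\lambda(\ol{u_0h}-v_0q)+\tau(\ol{u_0q}-v_0h)\bigr]\qquad\text{for all }\lambda,\tau .
\]
Hence $u_0=\ol{h(z)}/a(z)$ and $v_0=\ol{q(z)}/a(z)$.

Next take $(x,y)=(\dot q,\dot h)$. The function $u\dot h-v\dot q$ is $O(\zeta^{-2})$ at infinity, and its residue at $z$ has real part $-\dot a(z)/(2a(z))$. Therefore
\begin{equation}\label{eq:adot}
 \frac{\dot a(z)}{2a(z)}=\int k\,\Re(u\ol q-v\ol h)\dd A .
\end{equation}

We claim that $\Re(u\ol q-v\ol h)\le0$ at every $w\ne z$. Choose $\lambda,\tau$ so that the pair
\[
 \widetilde q=q-\lambda u-\tau v,\qquad \widetilde h=h-\ol\lambda v-\ol\tau u
\]
vanishes at $w$. This is possible because $|u(w)|\ne|v(w)|$, and solving the two equations gives
\begin{equation}\label{eq:lambda}
 \lambda=-\frac{q\ol u-\ol hv}{|v|^2-|u|^2}(w).
\end{equation}
For $\eta\ne0$, the function $\eta\widetilde q+\ol\eta\widetilde h$ solves \eqref{eq:vekua} off $z$. It is $O(|\zeta-z|^{-1})$ near $z$, vanishes at $w$, and equals $\eta$ at infinity. By \eqref{eq:sim} it equals $\eta e^s(\zeta-w)/(\zeta-z)$, so it has no other zero. As before, it follows that $|\widetilde h|<|\widetilde q|$ on $\Chat\setminus\{z,w\}$.

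The quotient $g=\widetilde h/\widetilde q$ thus satisfies $|g|<1$ and
\[
 \dbar g=m\,\frac{\ol{\widetilde q}}{\widetilde q}\,(1-|g|^2)
\]
off $\{z,w\}$. Since $g$ and $\dbar g$ are bounded, $g$ extends continuously and the equation holds on $\C$. Lemma~\ref{lem:ext}(b) gives
\[
 |\Gamma(m)-\ol\lambda|=|g'(\infty)|\le\Gamma(m),
\]
so $\Re\lambda\ge0$. The claim follows from \eqref{eq:lambda}, and then \eqref{eq:adot} gives $\dot a(z)\le0$.
\end{proof}

\begin{theorem}[Sarkar \cite{Sar2026}]\label{thm:ssa}
The inequality \eqref{SSA} holds for all Borel sets. On Borel sets, $\gamma$ is continuous along increasing sequences and countably subadditive.
\end{theorem}
\begin{proof}
For weights $m_0,m_1,m_2$, Proposition~\ref{prop:var} gives $a_{m_0+m_1+sm_2}\le a_{m_0+sm_2}$. Multiply by $m_2$ and integrate over $\C$ and over $0\le s\le1$. This yields
\[
 \Gamma(m_0+m_1+m_2)-\Gamma(m_0+m_1)\le\Gamma(m_0+m_2)-\Gamma(m_0).
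\]
For bounded open $U,V$, take $m_0,m_1,m_2$ to be $t$ times the indicators of $U\cap V$, $U\setminus V$, $V\setminus U$. Letting $t\to\infty$ proves \eqref{SSA} for $U,V$. Continuity from above then proves it for compact sets.

We now apply Choquet's theorem \cite{Ch1954}, \cite[Chapter~III]{DM1978}. Let a function on compact sets be increasing, strongly subadditive and continuous from above. Then its outer capacity is strongly subadditive and continuous along increasing sequences, and it agrees with the inner capacity on Borel sets. Countable subadditivity follows from these properties.
\end{proof}

\section{Three small sets and the cases of equality}\label{sec4}

\subsection{The response of a small weight}
Fix $\rho>0$, and let $m$ be a weight supported in $\ol D(0,r)$, where $r<\rho/2$. Let $\phi$ be holomorphic near $\ol D(0,\rho)$. By Section~\ref{sec3}, applied to a continuous extension of $\phi$, there is a unique continuous $F$ on $\ol D(0,\rho)$ with $F=\phi+\Ca(m\ol F)$. Put $\cT\phi=\Ca(m\ol F)$. The map $\cT$ is real-linear. The constants in the next estimate do not depend on the size of $m$.

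\begin{lemma}\label{lem:one}
If $r$ is small enough in terms of $\rho$ and $|\phi|\le1$ on $\ol D(0,\rho)$, then
\[
 \cT\phi(\zeta)=\frac{\Gamma(m)\,\ol{\phi(0)}}{\zeta}+O(r\Gamma(m))\qquad(|\zeta|\ge2\rho).
\]
The implied constant depends only on $\rho$.
\end{lemma}
\begin{proof}
Write $\Gamma=\Gamma(m)\le r$ and $\psi=\cT\phi$. We have
\[
 q^2=1+\Ca(2mq\ol h),\qquad qh=\Ca\bigl(m(|q|^2+|h|^2)\bigr).
\]
By Lemma~\ref{lem:ext}(a), both densities have $L^1$ norm at most $\Gamma$, and their integrals are $0$ and $\Gamma$. Expanding the Cauchy kernel about the origin gives
\begin{equation}\label{eq:far}
 q=1+O(r\Gamma),\qquad h=\Gamma/\zeta+O(r\Gamma)\qquad(|\zeta|\ge\rho).
\end{equation}

Norms and contour integrals below are taken on the circle $|\zeta|=\rho$. Let $N=\|\psi\|_{L^2}$. Since $\dbar(F^2)=2m|F|^2$ and $\oint\phi^2\dd\zeta=\oint\psi^2\dd\zeta=0$,
\[
 \int m|F|^2\dd A=\frac1{2\pi i}\oint\phi\psi\dd\zeta\le CN .
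\]
By Cauchy--Schwarz, the density $\sigma=\dbar(Fq)=m(\ol Fq+F\ol h)$ satisfies $\int|\sigma|\dd A\le C(N\Gamma)^{1/2}$.

Let $\Pi$ be the orthogonal projection of $L^2$ onto the negative powers of $\zeta$. Then $\Pi F=\psi$ and $\Pi(Fq)=\Ca\sigma$. By \eqref{eq:far},
\[
 \|\psi-\Ca\sigma\|_{L^2}\le\|F(1-q)\|_{L^2}\le Cr\Gamma(1+N).
\]
Thus $N\le C(N\Gamma)^{1/2}+Cr\Gamma(1+N)$, which gives $N\le C\Gamma$ for small $r$. It follows that $\int|\sigma|\dd A\le C\Gamma$. With $b=\int\sigma\dd A$, we obtain
\begin{equation}\label{eq:b}
 \|\psi-b/\zeta\|_{L^2}\le Cr\Gamma .
\end{equation}

It remains to find $b$. The function $\dbar(FF_\eta)=2m\Re(F\ol{F_\eta})$ is real. So for $|\eta|=1$, by \eqref{eq:far} and \eqref{eq:b}, the number
\[
 \frac1{2\pi i}\oint FF_\eta\dd\zeta=\eta b+\ol\eta\,\Gamma\phi(0)+O(r\Gamma)
\]
is real. Taking $\eta=1$ and $\eta=i$ gives $b=\Gamma\ol{\phi(0)}+O(r\Gamma)$. Cauchy's formula turns \eqref{eq:b} into a uniform bound on $|\zeta|\ge2\rho$.
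\end{proof}

\subsection{The third difference}

\begin{proposition}\label{prop:three}
Let $z_1,z_2,z_3$ be distinct, and let $E_j\subset\ol D(z_j,r)$ be compact. As $r\downarrow0$, uniformly in the sets $E_j$,
\begin{multline}\label{eq:three}
 \gamma(E_1\cup E_2\cup E_3)-\sum_{i<j}\gamma(E_i\cup E_j)+\sum_j\gamma(E_j)\\
 =-\bigl(c(z_1,z_2,z_3)^2+O(r)\bigr)\,\gamma(E_1)\gamma(E_2)\gamma(E_3).
\end{multline}
\end{proposition}
\begin{proof}
We prove the corresponding formula for weights $m_j$ supported in $\ol D(z_j,2r)$, with $\Gamma$ in place of $\gamma$ and sums in place of unions. This suffices. Indeed, we may then take $m_j=t\one_{U_j}$ for neighborhoods $U_j$ of $E_j$, let $t\to\infty$, and shrink $U_j$ to $E_j$.

Let $3\rho=\min_{i\ne j}|z_i-z_j|$. Let $\cT_j$ be the operator of Lemma~\ref{lem:one} for $m_j$, centered at $z_j$, and put $\Gamma_j=\Gamma(m_j)\le2r$. For $J\subset\{1,2,3\}$, let $F$ be the solution with $\eta=1$ for the weight $m_J=\sum_{j\in J}m_j$. By Lemma~\ref{lem:ext}(a), $F'(\infty)=\Gamma(m_J)$. Moreover,
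\[
 F=1+\sum_{j\in J}\psi_j,\qquad \psi_j=\Ca(m_j\ol F)=\cT_j\Bigl(1+\sum_{i\in J\setminus\{j\}}\psi_i\Bigr).
\]
For $i\ne j$, the operator $\cT_j$ has norm at most $C\Gamma_j\le Cr$ from the supremum norm on $\ol D(z_j,\rho)$ to that on $\ol D(z_i,\rho)$. Iteration therefore converges for small $r$ and gives
\[
 \Gamma(m_J)=\sum(\cT_{j_1}\cdots\cT_{j_n}1)'(\infty).
\]
The sum runs over nonempty words in the letters of $J$ with distinct consecutive letters. Each term is bounded by $C^n\Gamma_{j_1}\cdots\Gamma_{j_n}$.

In the alternating sum over $J$, only the words containing all three letters survive. Those of length at least four contribute $O(r)\Gamma_1\Gamma_2\Gamma_3$. For a permutation $(i,j,k)$, three applications of Lemma~\ref{lem:one} give
\[
 (\cT_i\cT_j\cT_k1)'(\infty)=-\Gamma_1\Gamma_2\Gamma_3\left(\frac1{(z_k-z_j)\ol{(z_i-z_j)}}+O(r)\right).
\]
By Mel'nikov's identity \cite{Me1995}, the six fractions add up to $c(z_1,z_2,z_3)^2$.
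\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
For a Borel set $X$, let $X^*$ be the set of points $x$ such that $\gamma(X\cap D(x,r))>0$ for every $r>0$. Countable subadditivity gives $\gamma(X\setminus X^*)=0$. In particular, $X^*$ is infinite when $\gamma(X)>0$. We also use the following form of \eqref{SSA}, for sets of finite capacity:
\begin{equation}\label{eq:dim}
 \gamma(X\cup Y)-\gamma(X)\le\gamma(X'\cup Y)-\gamma(X')\qquad(X'\subset X).
\end{equation}

(i) Suppose that $a_E(z)=1$. By \eqref{eq:dim}, every compact $E'\subset E$ satisfies $1=a_E(z)\le a_{E'}(z)\le1$. Let $z_2,z_3\in E^*$ be distinct. Apply \eqref{eq:three} with $z_1=z$, with $E_1=\ol D(z,s)$, and with $E_j=E\cap\ol D(z_j,r)$ for $j=2,3$. Dividing by $s$ and letting $s\downarrow0$, we get
\[
 0=a_{E_2\cup E_3}(z)-a_{E_2}(z)-a_{E_3}(z)+1=-\bigl(c(z,z_2,z_3)^2+O(r)\bigr)\gamma(E_2)\gamma(E_3).
\]
The last two factors are positive, so letting $r\downarrow0$ gives $c(z,z_2,z_3)=0$. Hence $E^*$ lies on a line $\ell$ through $z$, and $\gamma(E\setminus\ell)=0$.

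Conversely, suppose that $\gamma(E\setminus\ell)=0$ and $z\in\ell$. By \eqref{SA}, $a_E(z)=a_{E\cap\ell}(z)$. The slope of a compact subset of $\ell$ equals one at the other points of $\ell$; see \cite[Corollary~16.3]{ST1974} or the paragraph following \cite[Corollary~3.3]{Z2026}.

(ii) The conditions are sufficient by \eqref{SA} and Pommerenke's formula. Suppose now that equality holds. Then \eqref{SSA} gives $\gamma(X\cap Y)=0$. Applying \eqref{eq:dim} in each variable, we find
\[
 \gamma(X'\cup Y')=\gamma(X')+\gamma(Y')\qquad\text{for all Borel sets }X'\subset X,\ Y'\subset Y .
\]
Let $z_1\in X^*$ and $z_2,z_3\in Y^*$ be distinct. Choose compact sets of positive capacity $E_1\subset X$ and $E_2,E_3\subset Y$ with $E_j\subset\ol D(z_j,r)$. Since $\gamma$ is additive on $E_1$ and each of $E_2$, $E_3$, $E_2\cup E_3$, the left side of \eqref{eq:three} vanishes. Letting $r\downarrow0$ shows that the three points are collinear.

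Thus $X^*$ lies on the line $\ell$ through two chosen points of $Y^*$. By symmetry, $Y^*$ lies on the line through two points of $X^*$, and this line is again $\ell$.
\end{proof}

\section{Length and continuous analytic capacity}\label{sec5}

For a Borel set $X$, let $\cA(X)$ be the algebra of functions in $C(\Chat)$ that vanish at infinity and are holomorphic off some compact subset of $X$. Thus $\alpha(X)$ is the norm of the functional $g\mapsto g'(\infty)$ on $\cA(X)$. Let $\cB(X)\subset\cA(X)$ be the space of continuous Cauchy transforms of complex measures with compact support in $X$.

\subsection{The exceptional set}

\begin{lemma}\label{lem:S}
Every Borel set $X$ contains a Borel set $S$ of $\sigma$-finite length such that
\begin{equation}\label{eq:S}
 \gamma((X\setminus S)\cap D)\le C\alpha(X\cap2D)\qquad\text{for every disk }D .
\end{equation}
The constant $C$ is absolute.
\end{lemma}
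\begin{proof}
It suffices to find, for bounded $X$ and $t>\alpha(X)$, a Borel set $S\subset X$ of $\sigma$-finite length with $\gamma(X\setminus S)\le Ct$. Indeed, we may apply this to $X\cap D'$ for all rational disks $D'$ and all rational $t>\alpha(X\cap D')$, and take the union of the resulting sets. Every disk $D$ satisfies $D\subset D'\subset2D$ for some rational $D'$.

There is a complete separable metric $d$ on $X$ whose topology is finer than the Euclidean one and has the same Borel sets \cite[Theorem~13.1]{Ke1995}. Adding the Euclidean distance, we may assume that $d(x,y)\ge|x-y|$. Every $d$-compact set is compact in $\C$. Finite Borel measures on $X$ are inner regular with respect to $d$-compact sets. When $X$ is compact, the Euclidean metric will do.

\emph{Step 1.} We show that a family $\mathcal R$ of pairwise disjoint $d$-compact sets with $\gamma>t$ is countable. Suppose not. The nonempty $d$-compact sets form a complete separable space under the Hausdorff metric. After discarding countably many members, we may assume that $\mathcal R$ has no isolated points.

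For finite binary words $s$, choose recursively $R_s\in\mathcal R$ and a closed Hausdorff ball $\mathcal U_s$ about $R_s$, of radius $\varepsilon_s\le2^{-|s|}$. We require that $\mathcal U_{s0}\cup\mathcal U_{s1}\subset\mathcal U_s$. We also require that the closed Euclidean $\varepsilon_s$-neighborhoods $L_s$ of $R_s$ be pairwise disjoint for words of the same length. This is possible because the interior of $\mathcal U_s$ contains two distinct, hence disjoint, members of $\mathcal R$.

The family $\bigcap_n\bigcup_{|s|=n}\mathcal U_s$ is closed and totally bounded, hence compact, and it meets every $\mathcal U_s$. The union $L$ of its members is therefore a compact subset of $X$. Each $R_s$ lies within distance $2^{-|s|}$ of $L$.

Let $f_s$ be a test function for $\gamma(R_s)$ with $f_s'(\infty)=t$. For $n\ge|s|$, average the functions $f_\sigma$ over the words $\sigma$ of length $n$ that extend $s$. Along a diagonal subsequence, these averages converge weak-$*$ in $L^\infty(\C)$, for every $s$, to a function $g_s$. We have $|g_s|\le1$, and $g_s$ is holomorphic off $L_s$.

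Let $g$ be the function attached to the empty word. It is holomorphic off $L$, vanishes at infinity, and has $g'(\infty)=t$. For every $n$,
\[
 g=2^{-n}\sum_{|s|=n}g_s .
\]
Near any given point, all but at most one of these summands are holomorphic. So the essential oscillation of $g$ at each point is at most $2^{1-n}$, for every $n$. Hence $g$ agrees almost everywhere with an element of $\cA(X)$. This contradicts $t>\alpha(X)$.

\emph{Step 2.} Take a maximal family of pairwise disjoint $d$-compact sets that have finite length and satisfy $\gamma>t$. By Step~1 its union $S$ is a Borel set of $\sigma$-finite length. By maximality, $\gamma(R)\le t$ for every $d$-compact $R\subset X\setminus S$ of finite length.

Let $K\subset X\setminus S$ be compact, and let $\mu$ be a positive measure on $K$ with $U_\mu\le1$. For compact $K'\subset K\cap\{\Theta_\mu=0\}$, \eqref{eq:T2} gives $\mu(K')\le C\alpha(K')\le Ct$. A $d$-compact set $R\subset K\cap\{\Theta_\mu>1/n\}$ has finite length, so \eqref{eq:T1} gives $\mu(R)\le C\gamma(R)\le Ct$. By inner regularity, $\mu(K)\le Ct$. Another use of \eqref{eq:T1} gives $\gamma(K)\le Ct$.
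\end{proof}

\subsection{Approximation by continuous Cauchy transforms}
The next lemma is a form of Vitushkin's scheme. We give the proof because the approximants must lie in $\cB(X)$.

\begin{lemma}\label{lem:V}
Let $X$ be a Borel set. Let $f\in L^\infty(\C)$ be holomorphic off a compact set $P$, with $f(\infty)=0$. Let $\kappa=\gamma$, or let $f$ be continuous and $\kappa=\alpha$. Suppose that
\[
 \kappa(P\cap D)\le M\alpha(X\cap2D)
\]
for all sufficiently small disks $D$. Then for every small $\delta>0$ there is $g\in\cB(X)$ with
\[
 |f(z)-g(z)|\le C_M\,\omega(\delta)\min\{1,\delta/\dist(z,P)\}\quad\text{a.e.}
\]
Here $\omega(\delta)$ is the supremum of the oscillations of $f$ on disks of radius $\delta$, and $C_M$ depends only on $M$.
\end{lemma}
\begin{proof}
We may assume that $\omega(\delta)>0$. Let $D_j=D(z_j,\delta)$, where $z_j$ runs over $\delta(\Z+i\Z)$. Take a subordinate smooth partition of unity with $|\nabla\varphi_j|\le C/\delta$. Then $f=\sum_jT_{\varphi_j}f$, and only the disks meeting $P$ contribute.

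Fix such a disk and put $F=T_{\varphi_j}f/\omega(\delta)$. By \eqref{eq:loc}, $\|F\|_\infty\le C$. It suffices to find $G\in\cB(X\cap5D_j)$ with $\|G\|_\infty\le C_M$ and $F-G=O(z^{-3})$ at infinity. The maximum principle then gives $|F-G|\le C_M\min\{1,\delta^3|z-z_j|^{-3}\}$, and summing over $j$ proves the lemma.

For a polynomial $p$ of degree at most one, put $\Lambda_p(G)=(2\pi i)^{-1}\oint pG\dd\zeta$, integrating over a large circle. These are all the linear functionals of the first two Laurent coefficients, and $\Lambda_p(\Ca\mu)=\int p\dd\mu$. We will find, for each $p$, a function
\begin{equation}\label{eq:match}
 G\in\cB(X\cap5D_j)\quad\text{with}\quad\|G\|_\infty\le C_M,\quad|\Lambda_p(G)|\ge|\Lambda_p(F)| .
\end{equation}
This is enough. The coefficient pairs of the functions in $\cB(X\cap5D_j)$ of norm at most $C_M$ form a convex balanced set $\mathcal K\subset\C^2$. By \eqref{eq:match} and separation, the pair of $F$ lies in $\ol{\mathcal K}\subset2\mathcal K$.

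Suppose first that $p$ has no zero in $10D_j$. Then $|p-p(z_j)|\le|p(z_j)|/5$ on $2D_j$. By \eqref{eq:loc},
\[
 |\Lambda_p(F)|=\frac{|\langle\dbar f,p\varphi_j\rangle|}{\omega(\delta)}\le C|p(z_j)|\,\kappa(P\cap D_j)\le CM|p(z_j)|\,\alpha(X\cap2D_j).
\]
Let $\mu$ be a positive measure given by \eqref{eq:T3}, with compact support in $X\cap2D_j$ and mass comparable to $\alpha(X\cap2D_j)$. Since $|\int p\dd\mu|\ge\frac45|p(z_j)|\|\mu\|$, a multiple of $\Ca\mu$ satisfies \eqref{eq:match}.

Now let $p(\zeta)=\zeta-z_0$ with $z_0\in10D_j$. Cover $\C\setminus\{z_0\}$ by disks $B_k=D(w_k,r_k)$ with $|w_k-z_0|=10r_k$, using a bounded number of disks in each dyadic range of radii. Take a subordinate partition of unity with $|\nabla\chi_k|\le C/r_k$. The disks $3B_k$ have bounded overlap. Keep only those $B_k$ that meet $D_j$. For these, $r_k\le11\delta/9$ and $2B_k\subset5D_j$.

The functions $p\chi_k$ have uniformly bounded gradients, so $\Lambda_p(F)=\sum_k\langle\dbar F,p\chi_k\rangle$. By \eqref{eq:T3}, choose positive measures $\mu_k$ with $\Ca\mu_k\in\cB(X\cap2B_k)$, $|\Ca\mu_k|\le1$, and $\|\mu_k\|\approx\alpha(X\cap2B_k)$. In particular $\|\mu_k\|\le2r_k$. By \eqref{eq:loc},
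\[
 |\Lambda_p(F)|\le C\sum_kr_k\,\kappa(P\cap B_k)\le C_M\Sigma,\qquad\text{where }\Sigma=\sum_kr_k\|\mu_k\| .
\]
We may assume that $\Sigma>0$. For a small absolute constant $\varepsilon$, the indices with $r_k^2\le\varepsilon\Sigma$ contribute at most $C\varepsilon\Sigma\le\Sigma/2$ to $\Sigma$. The remaining indices form a finite set $I$, and
\[
 \sum_{k\in I}\frac{\|\mu_k\|}{r_k}=\sum_{k\in I}\frac{r_k\|\mu_k\|}{r_k^2}\le\frac1\varepsilon .
\]
Put $G_0=\sum_{k\in I}\theta_k\Ca\mu_k$, where $|\theta_k|=1$ and $\theta_k\int p\dd\mu_k\ge0$. Outside $3B_k$ we have $|\Ca\mu_k|\le\|\mu_k\|/r_k$. Bounded overlap therefore gives $\|G_0\|_\infty\le C+1/\varepsilon$. Also $|\int p\dd\mu_k|\ge8r_k\|\mu_k\|$, so $\Lambda_p(G_0)\ge4\Sigma$. A multiple of $G_0$ satisfies \eqref{eq:match}.
\end{proof}

\begin{lemma}\label{lem:dense}
Let $K$ be compact and let $S$ be a Borel set of $\sigma$-finite length, possibly empty. Then $\cB(K\setminus S)$ is uniformly dense in $\cA(K)$.
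\end{lemma}
\begin{proof}
The measures in \eqref{eq:T2} vanish on $S$. Restricting them to compact sets disjoint from $S$ gives $\alpha(K\cap D)\le C\alpha((K\setminus S)\cap D)$ for every disk $D$. Now apply Lemma~\ref{lem:V} with $\kappa=\alpha$, and note that $\omega(\delta)\to0$.
\end{proof}

\subsection{Reduction of the constant to one}
We now adapt Davie's argument \cite{Da1972}.

\begin{proposition}\label{prop:davie}
Let $P$ be a compact subset of a Borel set $X$. Suppose that, for some $M$, one has $\gamma(P\cap D)\le M\alpha(X\cap2D)$ for all sufficiently small disks $D$. Then $\gamma(P)\le\alpha(X)$.
\end{proposition}
\begin{proof}
Intersecting $X$ with a large disk, we may assume that it is bounded. By the maximum principle and the Hahn--Banach theorem, there is a compactly supported measure $\nu$ with
\[
 \|\nu\|=\alpha(X),\qquad \int g\dd\nu=g'(\infty)\quad(g\in\cA(X)).
\]
Put $v=1+\Ca\nu\in L^1_{\rm loc}$. Testing with $g=\Ca\one_L$ for compact $L\subset P$ and using Fubini's theorem, we get $\int_Lv\dd A=0$. So $v=0$ almost everywhere on $P$. Testing with $T_\varphi g\in\cA(X)$ gives
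\[
 \int\varphi g\dd\nu=-\int g\,v\,\dbar\varphi\dd A\qquad(g\in\cA(X),\ \varphi\in C_c^\infty(\C)).
\]
By dominated convergence, every bounded sequence $(G_k)$ in $\cA(X)$ that tends to zero pointwise off $P$ satisfies
\begin{equation}\label{eq:null}
 \int\varphi G_k\dd\nu\to0\qquad(\varphi\in C_c^\infty(\C)).
\end{equation}

Let $f$ be a test function for $\gamma(P)$. For each $n\ge1$, apply Lemma~\ref{lem:V} to $f^n$. It gives functions $g_{n,k}\in\cA(X)$ that tend to $f^n$ locally uniformly on $\Chat\setminus P$ as $k\to\infty$. Since $|f^n|\le1$, they satisfy $\|g_{n,k}\|_\infty\le C_M$ with a constant independent of $n$.

Pass to a subsequence of $(g_{1,k})$ that converges weakly in $L^2(|\nu|)$, and then to convex combinations of its tails. We may thus assume that $g_{1,k}$ converges $|\nu|$-almost everywhere to a function $\widetilde f$. For fixed $n$, apply \eqref{eq:null} to $G_k=g_{1,k}^n-g_{n,k}$. This gives
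\[
 \Bigl|\int\varphi\widetilde f^{\,n}\dd\nu\Bigr|\le C_M\int|\varphi|\dd|\nu|\qquad(\varphi\in C_c^\infty(\C)).
\]
Hence $|\widetilde f|^n\le C_M$ almost everywhere for $|\nu|$. Since $n$ is arbitrary, $|\widetilde f|\le1$. Therefore
\[
 |f'(\infty)|=\lim_k|g_{1,k}'(\infty)|=\Bigl|\int\widetilde f\dd\nu\Bigr|\le\alpha(X).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
For any Borel set $S$ of $\sigma$-finite length, Lemma~\ref{lem:dense} gives
\[
 \alpha(X)\le\alpha(X\setminus S)\le\gamma(X\setminus S).
\]
Now let $S$ be the set from Lemma~\ref{lem:S}. Every compact $P\subset X\setminus S$ satisfies the hypothesis of Proposition~\ref{prop:davie}. Hence $\gamma(X\setminus S)\le\alpha(X)$, and \eqref{eq:ess} is proved.

A minimizer in \eqref{eq:ess} remains a minimizer when we add a Borel set of $\sigma$-finite length to it. So any countable family of Borel sets has a common minimizer $S$. On that family $\alpha(X)=\gamma(X\setminus S)$. Strong subadditivity, continuity from below and countable subadditivity now follow from Theorem~\ref{thm:ssa}.

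Finally, suppose that $\alpha(X\cup Y)=\alpha(X)+\alpha(Y)$, with both terms positive and finite. Take a common minimizer $S$ for $X$, $Y$ and $X\cup Y$. Theorem~\ref{thmA}(ii), applied to $X\setminus S$ and $Y\setminus S$, gives a line $\ell$ with $\gamma(X\setminus(S\cup\ell))=0$. Then $\alpha(X)=0$ by \eqref{eq:ess}, a contradiction.
\end{proof}

\section{Cauchy capacity}\label{sec6}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Fix $\varepsilon>0$, and let $S\subset K$ be given by Lemma~\ref{lem:S} with $X=K$.

\emph{Step 1.} We find disjoint compact sets $R\subset S$ and $P\subset K\setminus S$ with
\begin{equation}\label{eq:RP}
 \Hm^1(R)<\infty,\qquad\gamma(R\cup P)>\gamma(K)-\varepsilon .
\end{equation}
By inner regularity of length, $S$ is the union of an increasing sequence of compact sets of finite length and a set of zero length. The latter has zero capacity. By Theorem~\ref{thm:ssa}, some member $R$ of the sequence satisfies $\gamma(R\cup(K\setminus S))>\gamma(K)-\varepsilon$. Choose a compact $L\subset R\cup(K\setminus S)$ with $\gamma(L)>\gamma(K)-\varepsilon$.

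The compact sets $P_n=\{z\in L:\dist(z,R)\ge1/n\}$ lie in $K\setminus S$, and $R\cup P_n$ increases to $R\cup L$. By Theorem~\ref{thm:ssa} again, $P=P_n$ satisfies \eqref{eq:RP} for large $n$.

If $P$ is empty, the Ahlfors function of $R$ is the required Cauchy transform. If $R$ is empty, then $\gamma(P)\le\alpha(K)$ by \eqref{eq:S} and Proposition~\ref{prop:davie}, and Lemma~\ref{lem:dense} finishes the proof. We may therefore assume that both sets are nonempty.

\emph{Step 2.} Let $3d=\dist(R,P)$ and $Q=\{z\in K:\dist(z,P)\le d\}$. Write $R_\eta$ for the closed $\eta$-neighborhood of $R$. For $0<\eta<d/2$, put $X_\eta=R_\eta\cup Q$.

A sufficiently small disk $D$ that meets $R$ has $2D\subset R_\eta$. One that meets $P$ misses $R$ and has $K\cap2D\subset Q$. In the first case by comparing radii, and in the second by \eqref{eq:S},
\[
 \gamma((R\cup P)\cap D)\le C\alpha(X_\eta\cap2D).
\]
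Proposition~\ref{prop:davie} gives $\alpha(X_\eta)\ge\gamma(R\cup P)$. Choose $f_\eta\in\cA(X_\eta)$ with $\|f_\eta\|_\infty\le1$ and $|f_\eta'(\infty)|>\gamma(K)-\varepsilon$.

\emph{Step 3.} Fix $\varphi\in C_c^\infty(\C)$ that equals one near $Q$ and zero near $R_d$. Then
\[
 p_\eta=T_\varphi f_\eta\in\cA(Q),\qquad u_\eta=f_\eta-p_\eta\in\cA(R_\eta),
\]
and these functions are bounded uniformly in $\eta$. Along a sequence $\eta\downarrow0$, we have $u_\eta\to u$ locally uniformly on $\Chat\setminus R$ and $p_\eta\to p$ locally uniformly on $\Chat\setminus Q$. The limits satisfy $|u+p|\le1$ off $R\cup Q$.

Consider $u+p_\eta$. On $R_d\setminus R$ it is uniformly close to $u+p$. Outside $R_d$ it is uniformly close to $f_\eta$. Since $R$ has zero area,
\[
 \|u+p_\eta\|_{L^\infty(\C)}\le1+o(1),\qquad|(u+p_\eta)'(\infty)|\ge\gamma(K)-\varepsilon-o(1).
\]
The function $u$ is the Cauchy transform of a measure on $R$, because $R$ has finite length. By Lemma~\ref{lem:dense}, $p_\eta$ is a uniform limit of Cauchy transforms of measures on $Q$. Adding the two measures and normalizing, we obtain a measure $\mu$ on $K$ with $\|\Ca\mu\|_{L^\infty(\C)}\le1$ and $|\mu(K)|>\gamma(K)-2\varepsilon$.
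\end{proof}

\section{Disks of a common radius}\label{sec7}

For a finite set $Z$, let $Z_r$ be the union of the closed disks of radius $r$ centered at its points. Given disjoint nonempty finite sets $Z,W$, put
\[
 \varrho(r)=\frac{\gamma(Z_r\cup W_r)}{\gamma(Z_r)+\gamma(W_r)}
\]
for those $r$ for which all the disks are disjoint. Younsi and Ransford \cite[Conjecture~8.1]{YR2013} conjectured that $\varrho$ is decreasing, which would imply \eqref{SA}. The conjecture is left open in \cite[Remark~1.5]{Sar2026}. By monotonicity and \eqref{SA}, one always has $1/2\le\varrho\le1$. In fact $\varrho$ can increase across almost this whole interval.

\begin{proposition}\label{prop:YR}
For every $\varepsilon>0$ there are $Z$, $W$ and admissible radii $r_1<r_2$ with $\varrho(r_1)<\frac12+\varepsilon$ and $\varrho(r_2)>1-\varepsilon$.
\end{proposition}
\begin{proof}
Let $\delta>0$ be small, and put $\Lambda=\delta(\Z+i\Z)$ and $N=\lfloor\delta^{-5/4}\rfloor$. With $\D$ the unit disk, take
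\[
 Z=\Lambda\cap\D,\qquad W=\bigl((\Lambda+\delta/2)\cap\D\bigr)\cup\{2,3,\dots,N+1\},\qquad r_1=\delta^{3/2},\quad r_2=\delta/5 .
\]
Both radii are admissible. As $\delta\downarrow0$, we have $Nr_1\to0$ and $Nr_2\to\infty$.

Pommerenke's formula gives $\gamma(W_{r_2})\ge Nr_2/2$, while $\gamma(Z_{r_2})\le2$. Hence $\varrho(r_2)\ge\gamma(W_{r_2})/(2+\gamma(W_{r_2}))\to1$.

For the smaller radius, consider $g(z)=\pi^{-1}\delta^2\sum_{w\in Z}(z-w)^{-1}$. This is a Riemann sum for $\Ca\one_\D$, which has modulus at most one. For $z\notin Z_{r_1}$ the error has three parts. The lattice squares with centers within $2\delta$ of $z$ contribute $O(\delta+\delta^2/r_1)$. The other squares contribute $O(\delta\log(1/\delta))$. The union of the squares differs from $\D$ by a set of area $O(\delta)$, whose Cauchy transform is $O(\delta^{1/2})$.

Thus $|g|\le1+O(\delta^{1/2})$ off $Z_{r_1}$, and $g'(\infty)\to1$. So $\gamma(Z_{r_1})\ge1-o(1)$. The same argument gives $\gamma(W_{r_1})\ge1-o(1)$. By \eqref{SA}, $\gamma(Z_{r_1}\cup W_{r_1})\le1+r_1+Nr_1=1+o(1)$. Hence $\varrho(r_1)\to1/2$.
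\end{proof}

\end{document}
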